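# Gaps between sums of two squares are not O(log X), and longer runs of composite polynomial values

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G(X)$ be the largest gap between consecutive sums of two squares up to $X$. Richards proved $G(X)\gg\log X$ in 1982, and later work improved only the constant. We prove that $G(X)/\log X\to\infty$. The same holds for every binary quadratic form of non-square discriminant. The main tool is a covering theorem whose solutions are smaller than any fixed power of the Chinese remainder modulus. We also show that every irreducible cubic of non-square discriminant has runs of $\gg\log X(\log\log X)^{3/2}(\log\log\log X)^{-1/2}$ consecutive composite values. The previous exponent of $\log\log X$ was $1$.

## 1. Introduction

Write $\log_j$ for the $j$-fold logarithm and $[H]=\{1,\dots,H\}$.

### Previous results

Long gaps in sieved sets are classically built in two stages. Small primes cover most of an interval. Then the Chinese remainder theorem gives each surviving position a prime of its own. For integers up to $X$, the second stage can afford only $O(\log X/\log_2X)$ survivors.

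For sieves of dimension one, this barrier was broken in 2026. The short-translate weight of [O] gives prime gaps $\gg\log X(\log_2X)^2\log_4X/(\log_3X)^2$. Radomskii [R1] adapted it to any irreducible polynomial and obtained $\gg\log X\log_2X$ consecutive composite values, improving on [FKMPT] and [FG].

For sums of two squares, the basic sieve of dimension $1/2$, the barrier remained. The known lower bounds for $G(X)$ are:

| Source | Lower bound |
|---|---|
| Erdős [E], 1951 | $\gg \log X/\sqrt{\log_2X}$ |
| Richards [Ri], 1982 | $(1/4-o(1))\log X$ |
| Dietmann, Elsholtz, Kalmynin, Konyagin, Maynard [DEKKM] | $(390/449-o(1))\log X$ |

In 2026, [R2] still records $\log X$ as the best known order of magnitude. The short-translate weight does not appear to help here: its normalizing sum diverges in dimension one, which is the source of its gain, but converges in dimension $1/2$.

### New results

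Let $\chi$ be a non-principal Dirichlet character modulo $q$. Let $\mathcal N_\chi$ be the set of positive integers $n$ such that $\chi(p)^{\operatorname{ord}_p n}=1$ for every prime $p\nmid q$.

**Theorem 1.** *For every $\varepsilon>0$ and every integer $H\ge H_0(\chi,\varepsilon)$, every interval of at least $e^{\varepsilon H}$ positive integers contains $H$ consecutive integers outside $\mathcal N_\chi$. In particular,*
$$\lim_{X\to\infty}\frac{G(X)}{\log X}=\infty .$$

For the non-principal character modulo $4$, $\mathcal N_\chi$ is the set of positive sums of two squares. The theorem also applies to the following sets, since each lies in some $\mathcal N_\chi$:

- the positive values of all binary quadratic forms of a given non-square discriminant;
- the norms of ideals of any number field containing a non-trivial abelian extension of $\mathbb Q$.

Theorem 1 follows from a covering theorem.

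**Theorem 2.** *Fix $K\ge2$, $\varepsilon\in(0,1)$ and a reduced residue class $a \bmod q$. There is a constant $M$ such that the following holds for all large integers $H$.*

*Let $S\subseteq[H]$ omit a residue class modulo every prime in $(K,H^{1/K}]$. Let $\mathcal A$ be a finite arithmetic progression of at least $e^{\varepsilon H}$ integers whose difference has no prime factor in $(2H,MH]$. Then there is $n\in\mathcal A$ such that, for every $s\in S$, some prime $p\equiv a\pmod q$ in $(2H,MH]$ divides $n+s$ exactly once.*

Such a set $S$ can have $CH/\log H$ elements, with $C$ as large as we like if $K$ is large. The Chinese remainder theorem would then need a progression of length $e^{(C+o(1))H}$.

Our last result improves the main theorem of [R1] by a power of $\log_2X$ for a class of polynomials.

**Theorem 3.** *Let $f\in\mathbb Z[t]$ be irreducible with positive leading coefficient. Suppose there is a Dirichlet character $\chi$ of order $\lambda\ge2$ such that $f$ has exactly one root modulo every large prime $p$ with $\chi(p)\ne1$. Then for large $X$ the interval $(X/2,X]$ contains*
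$$\gg_f\ \log X\,\frac{(\log_2X)^{1+1/\lambda}}{(\log_3X)^{1/\lambda}}$$
*consecutive integers $n$ with $f(n)$ composite. One may take $\lambda=2$ for every irreducible cubic of non-square discriminant, and for every irreducible binomial of odd prime degree.*

The proof of Theorem 1 has tower-type losses, and I claim no explicit rate of growth. Nothing here improves the known bounds for prime gaps or for $t^2+1$.

### Method and credit

As in [O] and [R1], we average over a progression instead of solving congruences. In those papers the weight is truncated so that every modulus is shorter than the progression. Here the moduli are an arbitrarily large fixed power of its length.

We split $S$ into boundedly many parts and give each part its own pool of primes. We then count, one part at a time, all ways of matching positions to prime divisors. Terms involving few primes of the newest pool are handled by induction. Terms involving many are small on average over all positions in $[H]$, by orthogonality. The main step, Proposition 9, shows that they cannot concentrate on the sparse set $S$.

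The proof uses several known ideas.

- Shifting by multiples of factors of the modulus is the $q$-van der Corput method [HB, GR].
- Weighted Cauchy–Schwarz against a sieve majorant comes from Green and Tao [GT].
- The majorant is the enveloping sieve of Ramaré and Ruzsa [RR].
- The first sieving stage in Theorems 1 and 3 is Richards's.

Gowers norms have also been applied to the analogous problem for Reed–Solomon codes [N, SW].

## 2. Theorem 2 implies Theorem 1

Assume $\varepsilon<1$ and put $\eta=\varepsilon/6$. Choose $a\in[q]$ coprime to $q$ with $\chi(a)\neq1$. Let $Q$ be the product, over primes $p\le\eta H$ with $p\nmid q$, of the least power of $p$ exceeding $2qH$. Then
$$\log Q\le 2\pi(\eta H)\log(2qH)\le(\varepsilon/3+o(1))H.$$

Let $\mathcal A$ consist of the $n$ with $qn\equiv a\pmod Q$ for which $n+1,\dots,n+H$ lie in the given interval. Then $|\mathcal A|\ge e^{\varepsilon H/2}$. Let $S$ be the set of $s\in[H]$ such that $qs+a$ has a prime factor exceeding $\eta H$.

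Suppose $s\in[H]\setminus S$. Since $\chi(qs+a)=\chi(a)\notin\{0,1\}$, some prime $p\le\eta H$ with $p\nmid q$ has $\chi(p)^{\operatorname{ord}_p(qs+a)}\ne1$. For $n\in\mathcal A$ we have $q(n+s)\equiv qs+a\pmod Q$, and $qs+a\le2qH$. Hence $\operatorname{ord}_p(n+s)=\operatorname{ord}_p(qs+a)$, and $n+s\notin\mathcal N_\chi$.

If $s\in S$, then $qs+a=mp$ with $p>\eta H$ and $m\le K:=2q/\eta$. So $S$ omits the class $-aq^{-1}$ modulo every prime in $(K,H^{1/K}]$. Theorem 2 gives $n\in\mathcal A$ such that each $n+s$ with $s\in S$ is exactly divisible by a prime $p\equiv a\pmod q$. These integers are also outside $\mathcal N_\chi$.

Taking $H=\lfloor\log X/(2\varepsilon)\rfloor$ and the interval $(X/4,X/2]$ gives the statement about $G(X)$. ∎

## 3. Cauchy–Schwarz for unbounded functions

Fix $k\ge2$ and put
$$m_0=2^k(2k+1),\qquad\theta=1/m_0,\qquad r=2^km_0 .$$
All functions are real, and all random variables take finitely many values.

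Let $F$ be a function of $k$ independent random variables $x_1,\dots,x_k$. Its box norm is defined by
$$\|F\|_\square^{2^k}=\mathbb E\prod_{\boldsymbol\omega\in\{0,1\}^k}F(x^{\boldsymbol\omega}),\qquad x^{\boldsymbol\omega}=(x_1^{\omega_1},\dots,x_k^{\omega_k}),$$
where the $x_i^0,x_i^1$ are independent copies of $x_i$. The Gowers–Cauchy–Schwarz inequality [GT, Appendix B] states that
$$\Big|\mathbb E\prod_{\boldsymbol\omega}F_{\boldsymbol\omega}(x^{\boldsymbol\omega})\Big|\le\prod_{\boldsymbol\omega}\|F_{\boldsymbol\omega}\|_\square .$$
Hölder's inequality gives $\|F\|_\square\le\|F\|_{2^k}$. Define the subadditive quantity
$$\|F\|_*=\inf\sum_t\|F_t\|_\square^{\theta}\,\|F_t\|_r^{1-\theta},$$
where the infimum is over finite decompositions $F=\sum_tF_t$.

A *system* consists of:

- finitely many independent random variables, each with a colour in $\{0,\dots,k\}$;
- a family of distinct *edges*, where an edge of *type* $i$ is a set of $k$ variables, one of each colour other than $i$;
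- for each edge $e$, a function $F_e$ of the variables in $e$.

**Lemma 4.**

*(i) If there are at most $m_0$ edges, then $|\mathbb E\prod_eF_e|\le\prod_e\|F_e\|_*$.*

*(ii) Suppose there are at most $2k+1$ edges. Put $W_e=F_e$ for edges of type $0$. For the other edges let $W_e\ge|F_e|$ be a function of the variables in $e$. Then $|\mathbb E\prod_eF_e|\le\prod_e\|W_e\|_*$.*

*Proof.* (i) Fix an edge $e_0=\{x_1,\dots,x_k\}$ and condition on the variables outside it. Every other edge misses some $x_i$. So the product of the other functions can be grouped as $u_1\cdots u_k$, with $u_i$ not depending on $x_i$.

Apply Gowers–Cauchy–Schwarz with $F_{e_0}$ at $\boldsymbol\omega=\mathbf 0$, with $u_i$ at the $i$-th unit vector, and with $1$ elsewhere. This bounds the conditional expectation by $\|F_{e_0}\|_\square\prod_i\|u_i\|_{2^k}$. Apply Hölder's inequality to each $u_i$, and then to the outside variables. This gives
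$$\Big|\mathbb E\prod_eF_e\Big|\le\|F_{e_0}\|_\square\prod_{e\ne e_0}\|F_e\|_r .$$
Hölder's inequality also gives the bound $\prod_e\|F_e\|_r$. Take the geometric mean of all these bounds, with weight $\theta$ for each $e_0$ and the remaining weight on the last. We obtain
$$\Big|\mathbb E\prod_eF_e\Big|\le\prod_e\|F_e\|_\square^\theta\|F_e\|_r^{1-\theta}.$$
Multilinearity gives (i).

(ii) We prove the following by induction on $i=0,\dots,k$: the bound holds if there are at most $2^{k-i}(2k+1)$ edges and $F_e=W_e$ for all types outside $\{1,\dots,i\}$. The case $i=0$ is (i), and the case $i=k$ is (ii).

For $i\ge1$, let $W$ be the product of the $W_e$ over edges of type $i$. These edges contain no variable of colour $i$. Let $J$ be the product of the $F_e$ over all other edges, averaged over the variables of colour $i$. Then
$$\Big|\mathbb E\prod_eF_e\Big|^2\le\mathbb E[W]\ \mathbb E[WJ^2].$$
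Expand $J^2$ by duplicating the variables of colour $i$. Each edge not of type $i$ contains exactly one such variable, so it becomes two distinct edges. Both expectations on the right are therefore systems covered by the case $i-1$. The product of their bounds is $\prod_e\|W_e\|_*^2$. ∎

## 4. Parameters and the majorant

In Sections 4–7 we work under the hypotheses of Theorem 2. Put
$$d=H/\log H,\qquad\sigma=\varepsilon/100,\qquad Y=\lceil e^{2\sigma H}\rceil .$$
Selberg's upper bound sieve gives $|S|\le C_0d$, with $C_0=C_0(K)\ge1$. Put $k=\lceil C_0/\sigma\rceil+2$. Then $S$ can be split into $k$ sets of size at most $\sigma d$.

The letters $C\ge1$ and $c\in(0,1]$ denote varying constants that depend **only on $K$ and $\varepsilon$**. The constant $M$ is chosen in Section 7. Until then it affects only how large $H$ must be.

For $f:\mathbb Z\to\mathbb R$ supported on $[H]$, write $\|f\|_r^r=\mathbb E_{v\in[H]}|f(v)|^r$ and
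$$\|f\|_U^{2^k}=H^{-k-1}\sum_{v\in\mathbb Z,\ \mathbf h\in\mathbb Z^k}\ \prod_{\boldsymbol\omega\in\{0,1\}^k}f(v+\boldsymbol\omega\cdot\mathbf h).$$

**Lemma 5.** *There are functions $\nu_0,\dots,\nu_{\ell_0}$ supported on $[H]$, with sum $\nu\ge0$, such that $\nu=\log H$ on $S$, $\ \mathbb E_{[H]}\nu\le C$, and*
$$\|\nu_\ell\|_r\le C(\ell+1)^C,\qquad\|\nu_\ell\|_U\le C2^{-c\ell},\qquad\sum_\ell|\nu_\ell|\le H^{1/k},\qquad2^{\ell_0}\le H^{1/k}.$$

*Proof.* Let $R=H^\rho$, where $\rho\le1/K$ is sufficiently small in terms of $k$. For a prime $p\in(K,R]$, let $c_p$ be the omitted class, and put
$$\xi_p(v)=\frac{1-p\mathbf 1_{v\equiv c_p\ (p)}}{p-1}.$$
Over a full period,
$$|\xi_p|\le1,\qquad\mathbb E\xi_p=0,\qquad\mathbb E|\xi_p|=\frac2p,\qquad\xi_p^2=\frac1{p-1}-\frac{p-2}{p-1}\,\xi_p .$$

Let $m$ range over squarefree products of these primes, and put $\xi_m=\prod_{p\mid m}\xi_p$. It is standard that $J:=\sum_{m\le R}1/\varphi(m)\gg_K\log R$. On $[H]$ define
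$$\nu=\frac{\log H}{J^2}\Big(\sum_{m\le R}\xi_m\Big)^2=\sum_{m\le R^2}\alpha_m\xi_m ,$$
where the second form comes from the identity for $\xi_p^2$. On $S$ we have $\xi_m=1/\varphi(m)$, so $\nu=\log H$ there.

A product $\xi_{m_1}\xi_{m_2}$ contributes to $\alpha_m$ only if $m_1=b_1b_3z$, $m_2=b_2b_3z$ and $m=b_1b_2b_3$. Its coefficient then has size at most $1/\varphi(z)$. Summing over $z\le R$ gives
$$|\alpha_m|\le 3^{\omega(m)}J^{-1}\log H\le C3^{\omega(m)}.$$
Let $\nu_\ell$ be the part of the sum with $2^\ell\le m<2^{\ell+1}$. The last two claimed bounds hold if $\rho$ is small.

In the remaining estimates we replace averages by complete averages. For $\|\cdot\|_U$ this means counting lattice points in residue classes in a convex subset of $[-H,H]^{k+1}$. The total error is $R^{O_k(1)}/H\le R^{-2}\le 2^{-\ell}$. In particular $\mathbb E_{[H]}\nu\le\alpha_1+1\le C$.

Recall that $r$ is even. In the complete average of $\xi_{m_1}\cdots\xi_{m_r}$, each prime that occurs contributes a factor of size at most $2/p$. Hence
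$$\|\nu_\ell\|_r^r\le C\prod_{p<2^{\ell+1}}\Big(1+\frac{2\cdot4^r}p\Big)\le C(\ell+1)^C .$$

Finally consider the complete average of $\prod_{\boldsymbol\omega}\xi_{m_{\boldsymbol\omega}}(v+\boldsymbol\omega\cdot\mathbf h)$. A prime that occurs once contributes $0$. A prime that occurs at least twice contributes at most $4/p^2$ in size, because any two of the forms are independent modulo $p$. Grouping by the least common multiple $m\geq 2^\ell$ gives
$$\|\nu_\ell\|_U^{2^k}\le2^{-\ell}+C\sum_{m\ge2^\ell}\frac{(4^{2^k+1})^{\omega(m)}}{m^2}\le C2^{-\ell/2}.\qquad∎$$

Let $V$ be an index set with $|V|\le k\sigma d$. For $\boldsymbol\ell\in\{0,\dots,\ell_0\}^V$ and $\mathbf v\in\mathbb Z^V$, put
$$\nu^V(\mathbf v)=\prod_{p\in V}\nu(v_p),\qquad\nu^V_{\boldsymbol\ell}(\mathbf v)=\prod_{p\in V}\nu_{\ell_p}(v_p),$$
$$|\boldsymbol\ell|=\sum_p\ell_p,\qquad\Pi(\boldsymbol\ell)=\prod_p(\ell_p+1).$$
Then $\nu^V=\sum_{\boldsymbol\ell}\nu^V_{\boldsymbol\ell}$. Since $H^{\sigma d}\le Y$,
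$$\nu^V\le Y,\qquad|\nu^V_{\boldsymbol\ell}|\le Y,\qquad Y^{-1}\le2^{-c|\boldsymbol\ell|}.\tag{1}$$

We shall twice use the following interpolation step:
$$|\Phi(\boldsymbol\ell)|\le C^d\min\big(2^{-c|\boldsymbol\ell|},\ \gamma\,\Pi(\boldsymbol\ell)^C\big)\ \text{ for all }\boldsymbol\ell\quad\Longrightarrow\quad\sum_{\boldsymbol\ell}|\Phi(\boldsymbol\ell)|\le C^d\gamma^{1/2}.\tag{2}$$
To see this, bound the minimum by the geometric mean. The sum then factors into $|V|$ convergent series.

**Lemma 6.** *Let $\Gamma=\prod_{p\in V}\mathbb Z/N_p\mathbb Z$ with all $N_p\ge2H$. Regard $\nu^V$ and $\nu^V_{\boldsymbol\ell}$ as functions on $\Gamma$, using representatives in $[N_p]$. Let $z\in\Gamma$. Let $\zeta_1,\dots,\zeta_k$ be independent random elements of $\Gamma$, each taking every value with probability at most $B/|\Gamma|$. Then*
$$\|\nu^V_{\boldsymbol\ell}(z+\zeta_1+\dots+\zeta_k)\|_*\le BC^{d}2^{-c|\boldsymbol\ell|},\qquad\|\nu^V(z+\zeta_1+\dots+\zeta_k)\|_*\le BC^{d}.$$

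*Proof.* Let $F$ be the first function. For each $i$, the quantity $\|F\|_\square^{2^k}$ is an average over $\zeta_i^0,\zeta_i^1$ of a nonnegative function, namely a power of a box norm in the other variables. So replacing $\zeta_i$ by a uniform variable costs a factor of at most $B^2$. Doing this for every $i$ costs at most $B^{2k/2^k}\le B$ in the norm.

With uniform variables, the box norm is the product of the Gowers norms $\|\nu_{\ell_p}\|_{U^k(\mathbb Z/N_p\mathbb Z)}$. A relation $v_1+v_2=v_3+v_4$ in $[H]$ holds modulo $N_p$ only if it holds in $\mathbb Z$. So cubes modulo $N_p$ with vertices in $[H]$ are integer cubes, and each Gowers norm is at most $\|\nu_{\ell_p}\|_U$. Thus
$$\|F\|_\square\le B\prod_p\|\nu_{\ell_p}\|_U .$$

The sum $z+\sum_i\zeta_i$ also has density at most $B$, so $\|F\|_r\le B\prod_p\|\nu_{\ell_p}\|_r$. Lemma 5 gives the first bound. Summing over $\boldsymbol\ell$ gives the second. ∎

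## 5. Products of periodic functions in short progressions

For a set $V$ of primes write $P_V=\prod_{p\in V}p$. A *block* is a set, possibly empty, of at most $\sigma d$ primes in $(2H,MH]$. For large $H$, every block $V$ has $P_V\le Y$.

For an integer $n$, let $n_p\in[p]$ be defined by $p\mid n+n_p$. Write $\nu^V[n]=\nu^V((n_p)_{p\in V})$, and similarly $\nu^V_{\boldsymbol\ell}[n]$.

We use the following fact freely. Suppose a progression $\mathcal A$ has at least $P$ terms and difference coprime to $P$. Then the number of its terms in any class modulo $P$ is within $1$ of $|\mathcal A|/P$, and hence within a factor $2$ of it.

In this section and the next, $V_1,\dots,V_k$ are disjoint blocks with union $V$.

**Lemma 7.** *Let $\mathcal A$ be a progression with $|\mathcal A|\ge Y^{10}$ and difference $Q$ coprime to $P_V$. Then*
$$\big|\mathbb E_{n\in\mathcal A}\nu^V_{\boldsymbol\ell}[n]\big|\le C^d2^{-c|\boldsymbol\ell|},\qquad\mathbb E_{n\in\mathcal A}\nu^V[n]\le C^d,\qquad\mathbb E_{n\in\mathcal A}\nu^V_{\boldsymbol\ell}[n]^2\le C^d\Pi(\boldsymbol\ell)^C .$$

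*Proof.* Let $y_0,\dots,y_k$ be independent and uniform in $[Y]$, with $y_i$ of colour $i$. Replace $n$ by
$$n+Q\,(y_0+P_{V_1}y_1+\dots+P_{V_k}y_k).$$
This moves $\mathcal A$ by at most $Y^3$ steps. By (1), it changes the first average by at most $2Y^4/|\mathcal A|\le2^{-c|\boldsymbol\ell|}$.

Now fix $n$. The factor belonging to $V_i$ does not depend on $y_i$, so it is a function on an edge of type $i$. Each of the other $k$ shifts has density at most $2$ modulo $P_{V_i}$. Lemmas 4(i) and 6 give the first bound, and summing over $\boldsymbol\ell$ gives the second.

For the third bound, separate the $k$ blocks by Hölder's inequality. The average is then at most $2\prod_p\|\nu_{\ell_p}\|_{2k}^2$, and $2k\le r$. ∎

Call $g=g_1\cdots g_k$ a *majorized product* if each $g_i$ has period $P_{V_i}$ and $0\le g_i(n)\le\nu^{V_i}[n]$.

For any function $g$, progression $\mathcal A$, block $T$, subset $U\subseteq T$ and $\mathbf v\in\mathbb Z^T$, define
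$$\mathcal A_U(\mathbf v)=\{n\in\mathcal A:\ p\mid n+v_p\text{ for all }p\in U\},\qquad\beta_U(\mathbf v)=\frac{P_U}{|\mathcal A|}\sum_{n\in\mathcal A_U(\mathbf v)}g(n),$$
$$D_T(\mathbf v)=\mathbb E_{n\in\mathcal A}\,g(n)\prod_{p\in T}\big(p\mathbf 1_{p\mid n+v_p}-1\big)=\sum_{U\subseteq T}(-1)^{|T\setminus U|}\beta_U(\mathbf v).\tag{3}$$

**Lemma 8.** *Let $g$ be a majorized product and $T$ a block disjoint from $V$. Let $|\mathcal A|\ge Y^{12}$, with difference $Q$ coprime to $P_VP_T$. Then $|D_T|\le C^d$, and*
$$\big|\mathbb E_{\mathbf v\in[H]^T}\,\nu^T_{\boldsymbol\ell}(\mathbf v)D_T(\mathbf v)^2\big|\le C^d2^{-c|\boldsymbol\ell|}.$$

*Proof.* Lemma 7, applied to $\mathcal A_U(\mathbf v)$, gives $0\le\beta_U\le C^d$. This proves the first claim. By (3), it remains to bound
$$I=H^{-|T|}\sum_{\mathbf v\in\mathbb Z^T}\nu^T_{\boldsymbol\ell}(\mathbf v)\,\beta_U(\mathbf v)\,\beta_{U'}(\mathbf v)\qquad(U,U'\subseteq T).$$

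Take independent uniform variables $y_0,y_0'\in[Y]$ of colour $0$, and $(\mathbf u_i,y_i)\in[H]^T\times[Y]$ of colour $i$ for $1\le i\le k$. Let $t_i\in[0,P_TP_{V_i})$ be the solution of
$$t_i\equiv0\pmod{P_{V_i}},\qquad Qt_i\equiv-u_{i,p}\pmod p\quad(p\in T).$$
Put
$$\tau_i=t_i+P_TP_{V_i}y_i,\qquad\mathbf u=\sum_i\mathbf u_i,\qquad\tau=P_Ty_0+\sum_i\tau_i,\qquad\tau'=P_Ty_0'+\sum_i\tau_i .$$
Then $0\le\tau,\tau'\le Y^4$.

For $p\in T$, adding $Q\tau$ or $Q\tau'$ maps the class $-v_p$ to the class $-v_p-u_p$. So $\mathcal A_U(\mathbf v)+Q\tau$ differs from $\mathcal A_U(\mathbf v+\mathbf u)$ in at most $2Y^4$ elements, and similarly for $U'$ and $\tau'$. Replace $\mathbf v$ by $\mathbf v+\mathbf u$ in $I$, use (1), and average. This gives
$$I=\frac{P_UP_{U'}}{H^{|T|}|\mathcal A|^2}\sum_{\mathbf v\in(-kH,H]^T}\ \sum_{\substack{n\in\mathcal A_U(\mathbf v)\\ n'\in\mathcal A_{U'}(\mathbf v)}}\mathbb E\Big[\nu^T_{\boldsymbol\ell}(\mathbf v+\mathbf u)\,g(n+Q\tau)\,g(n'+Q\tau')\Big]+O\Big(\frac{Y^8}{|\mathcal A|}\Big).$$
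The error is acceptable by (1). The outer sums have total weight at most $4(k+1)^{|T|}$.

For fixed $\mathbf v,n,n'$, the expectation is a system with $2k+1$ edges.

- The factor $\nu^T_{\boldsymbol\ell}(\mathbf v+\mathbf u)$ has type $0$. Its arguments lie in $(-kH,(k+1)H]$, so it may be read modulo $N_p=(2k+1)H$. Lemma 6 applies with $B=(2k+1)^{|T|}\le C^d$.
- The factors $g_i(n+Q\tau)$ and $g_i(n'+Q\tau')$ have type $i$, because $P_{V_i}\mid\tau_i$. So do their majorants $\nu^{V_i}[\,\cdot\,]$. The shifts $QP_Ty_0$, $QP_Ty_0'$ and $Q\tau_{i'}$ with $i'\ne i$ each have density at most $2$ modulo $P_{V_i}$. Lemma 6 applies to the majorants with $B=2$.

Lemma 4(ii) bounds the expectation by $C^d2^{-c|\boldsymbol\ell|}$. ∎

Taking the $\mathbf u_i$ in $[H]^T$, rather than in complete residue systems, is what keeps $C$ independent of $M$.

## 6. The main estimate

Let $\mathcal P$ be a nonempty set of primes in $(2H,MH]$. Put
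$$\mu=\sum_{p\in\mathcal P}\frac1p,\qquad\delta=\frac1{\mu\log H},\qquad E_j(g)=\sum_{\substack{T\subseteq\mathcal P\\|T|=j}}\frac1{\mu^jP_T}\sum_{\mathbf v\in S^T}|D_T(\mathbf v)| .$$

**Proposition 9.** *There is $C_1=C_1(K,\varepsilon)$ with the following property. Let $g$ be a majorized product, with $V\cap\mathcal P=\varnothing$, and suppose $\delta\le1$. Let $|\mathcal A|\ge Y^{20}$, with difference coprime to all primes in $V\cup\mathcal P$. Then*
$$E_j(g)\le C_1^{\,d}\,\delta^{j/64}\qquad(1\le j\le\sigma d).$$

*Proof.* Throughout, $T$ and $T'$ range over $j$-element subsets of $\mathcal P$, and $\mathbb E_{\mathbf v}$ is the average over $[H]^T$. Put
$$w_T=\frac{(\delta H)^j}{P_T},\qquad\gamma_T=\mathbb E_{\mathbf v}|D_T(\mathbf v)| .$$
Since $\delta H\mu=d$ and $\nu=\log H$ on $S$,
$$\sum_Tw_T\le\frac{d^j}{j!}\le e^d,\qquad E_j(g)\le\sum_Tw_T\,\mathbb E_{\mathbf v}\nu^T|D_T| .\tag{4}$$

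**Step 1: the average over all positions.** We show that
$$\sum_Tw_T\gamma_T\le C^d\delta^{j/8}.\tag{5}$$
The left side equals $\mathbb E_{\mathcal A}\,g\Psi$, where
$$\Psi=\delta^j\sum_T\Psi_T,\qquad\Psi_T(n)=\sum_{\mathbf v\in[H]^T}\operatorname{sgn}D_T(\mathbf v)\prod_{p\in T}\Big(\mathbf 1_{p\mid n+v_p}-\frac1p\Big).$$
Here $|\Psi_T|\le\prod_{p\in T}b_p$, where $b_p(n)=\mathbf 1_{n_p\le H}+H/p\le2$.

Under the complete average the $\Psi_T$ are orthogonal, since $\Psi_T$ has mean zero in each coordinate $n\bmod p$ with $p\in T$. Moreover $\Psi_T$ is an orthogonal projection of a function bounded by $\prod_{p\in T}\mathbf 1_{n_p\le H}$. So its mean square is at most $H^j/P_T$. By (4), the complete average of $\Psi^2$ is at most $\delta^je^d$.

Passing to $\mathcal A$ changes this by at most $\delta^{2j}4^{|\mathcal P|+j}\cdot2Y^2/|\mathcal A|$. This is at most $\delta^j$, since $|\mathcal P|=o(H)$. Hence
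$$\mathbb E_{\mathcal A}\Psi^2\le2e^d\delta^j.\tag{6}$$

Next, for any function $\Theta$,
$$|\mathbb E_{\mathcal A}\Psi^2\Theta|\le2e^{8d}\max_{\mathcal A'}|\mathbb E_{\mathcal A'}\Theta|,\tag{7}$$
where $\mathcal A'$ ranges over the intersections of $\mathcal A$ with residue classes to the moduli $P_{T\cup T'}$. To see this, expand $\Psi^2$ and split $\mathcal A$ into the classes on which $\Psi_T\Psi_{T'}$ is constant. The total absolute weight of the averages $\mathbb E_{\mathcal A'}\Theta$ is at most twice the complete average of
$$\Big(\delta^j\sum_T|\Psi_T|\Big)^2\le\prod_{p\in\mathcal P}(1+\delta b_p)^2\le\prod_{p\in\mathcal P}(1+4\delta b_p).$$
Each $b_p$ has mean $2H/p$, so this average is at most $e^{8\delta H\mu}=e^{8d}$.

Lemma 7 applies to every $\mathcal A'$. Put $\Phi(\boldsymbol\ell)=\mathbb E_{\mathcal A}\Psi^2\nu^V_{\boldsymbol\ell}$. By (7) and Lemma 7, $|\Phi(\boldsymbol\ell)|\le C^d2^{-c|\boldsymbol\ell|}$. By (6), (7) and Lemma 7,
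$$|\Phi(\boldsymbol\ell)|\le(\mathbb E_{\mathcal A}\Psi^2)^{1/2}\big(\mathbb E_{\mathcal A}\Psi^2(\nu^V_{\boldsymbol\ell})^2\big)^{1/2}\le C^d\delta^{j/2}\Pi(\boldsymbol\ell)^C .$$
So (2) gives $\mathbb E_{\mathcal A}\Psi^2\nu^V\le C^d\delta^{j/4}$. Since $0\le g\le\nu^V$,
$$|\mathbb E_{\mathcal A}\,g\Psi|\le(\mathbb E_{\mathcal A}\nu^V)^{1/2}(\mathbb E_{\mathcal A}\nu^V\Psi^2)^{1/2}\le C^d\delta^{j/8}.$$
This is (5).

**Step 2: no concentration on $S$.** Fix $T$. Cauchy–Schwarz and the bound $|D_T|\le C^d$ give
$$|\mathbb E_{\mathbf v}\nu^T_{\boldsymbol\ell}D_T^2|\le\big(\mathbb E_{\mathbf v}(\nu^T_{\boldsymbol\ell})^2\big)^{1/2}(\mathbb E_{\mathbf v}D_T^4)^{1/2}\le C^d\,\Pi(\boldsymbol\ell)^C\,\gamma_T^{1/2}.$$
Combining this with Lemma 8 and (2), we get $\mathbb E_{\mathbf v}\nu^TD_T^2\le C^d\gamma_T^{1/4}$. Since $\mathbb E_{\mathbf v}\nu^T\le C^d$, it follows that
$$\mathbb E_{\mathbf v}\nu^T|D_T|\le C^d\gamma_T^{1/8}.$$

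By (4), (5) and Hölder's inequality,
$$E_j(g)\le C^d\Big(\sum_Tw_T\Big)^{7/8}\Big(\sum_Tw_T\gamma_T\Big)^{1/8}\le C^d\delta^{j/64}.\qquad∎$$

## 7. Proof of Theorem 2

Put $B_0=3C_0k+k+1$ and $M_0=2$. For $i=1,\dots,k$ in turn, choose $\delta_i^*\in(0,1]$ and then $M_i$ so that
$$4^{M_{i-1}}C_1\,(\delta_i^*)^{\sigma/(64k)}\le e^{-B_0-1},\qquad M_i=M_{i-1}\exp\big(2\varphi(q)/\delta_i^*\big).\tag{8}$$
Set $M=M_k$. This is not circular, because $C_1$ does not depend on $M$.

Call the following data *admissible*:

- disjoint sets $S_1,\dots,S_k\subseteq S$ with $|S_i|\le\sigma d$;
- sets $\mathcal P_i$ of primes in $(M_{i-1}H,M_iH]$ with $\mu_i:=\sum_{p\in\mathcal P_i}1/p\ge1/(\delta_i^*\log H)$.

A *matching* is an injection $\pi$ defined on $\bigcup_iS_i$ with $\pi(S_i)\subseteq\mathcal P_i$ for all $i$. Put
$$Z=\sum_\pi\prod_s\frac1{\pi(s)}.$$

**Proposition 10.** *Take admissible data. Let $|\mathcal A|\ge Y^{21}$, with difference coprime to all primes in $\bigcup_i\mathcal P_i$. Then $Z>0$, and the number of pairs $(n,\pi)$ with $n\in\mathcal A$ and $\pi(s)\mid n+s$ for all $s\in\bigcup_i S_i$ is $(1+O(e^{-d}))Z|\mathcal A|$.*

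*Proof.* Put
$$F_i(n)=\mu_i^{-|S_i|}\sum_{\pi:S_i\hookrightarrow\mathcal P_i}\ \prod_{s\in S_i}\mathbf 1_{\pi(s)\mid n+s},\qquad\bar F_i=\sum_{\pi:S_i\hookrightarrow\mathcal P_i}\ \prod_{s\in S_i}\frac1{\mu_i\pi(s)} .$$
Choose the values of $\pi$ one at a time. The primes already used have reciprocal sum at most $\sigma d/(2H)\le\mu_i/2$. Hence $e^{-d}\le\bar F_i\le1$.

Let $\Delta_i=\exp((3C_0i-B_0)d)$. We claim that
$$\big|\mathbb E_{\mathcal A}F_1\cdots F_i-\bar F_1\cdots\bar F_i\big|\le\Delta_i\tag{9}$$
for every progression $\mathcal A$ with at least $Y^{20+i/k}$ terms and difference coprime to the primes in $\mathcal P_1\cup\dots\cup\mathcal P_i$. Since $\Delta_k=e^{-(k+1)d}$, the case $i=k$ gives the proposition.

The case $i=0$ is trivial. Let $i\ge1$ and assume (9) for $i-1$. Write $F=F_1\cdots F_{i-1}$ and $\bar F=\bar F_1\cdots\bar F_{i-1}$. We use the notation of Section 6 with $\mathcal P=\mathcal P_i$.

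**Expansion.** Substitute $\mathbf 1_{p\mid n+s}=p^{-1}\big(1+(p\mathbf 1_{p\mid n+s}-1)\big)$ into $F_i$ and expand. This gives
$$F_i(n)=\bar F_i+\sum_{\substack{T\subseteq\mathcal P_i\\1\le|T|\le\sigma d}}\frac1{\mu_i^{|T|}P_T}\sum_{\mathbf v\in S^T}\kappa(T,\mathbf v)\prod_{p\in T}\big(p\mathbf 1_{p\mid n+v_p}-1\big).$$
Here $\kappa(T,\mathbf v)=0$ unless the $v_p$ are distinct elements of $S_i$. In that case $\kappa(T,\mathbf v)$ is the sum of $\prod_{s\in S_i\setminus\{v_p:\,p\in T\}}(\mu_i\pi(s))^{-1}$ over the injections $\pi$ extending $v_p\mapsto p$. So $0\le\kappa\le1$, and
$$\big|\mathbb E_{\mathcal A}FF_i-\bar F_i\,\mathbb E_{\mathcal A}F\big|\le\sum_{1\le j\le\sigma d}E_j(F).\tag{10}$$

**Terms with $j\le\sigma d/k$.** For $U\subseteq T$ we have $P_U\le(MH)^{\sigma d/k}\le\frac12Y^{1/k}$. So the induction hypothesis applies to $\mathcal A_U(\mathbf v)$. With $g=F$ it gives
$$|\beta_U(\mathbf v)-\bar F|\le\Delta_{i-1}+2P_U/|\mathcal A|\le2\Delta_{i-1}.$$
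The main terms cancel in (3), so $|D_T|\le2^{j+1}\Delta_{i-1}$. These $j$ therefore contribute to (10) at most
$$2\Delta_{i-1}\sum_j\frac{(2|S|)^j}{j!}\le2e^{2C_0d}\Delta_{i-1}.$$

**Terms with $j>\sigma d/k$.** For each $i'<i$, split $F_{i'}$ according to the image $V_{i'}$ of $\pi$. The resulting piece has period $P_{V_{i'}}$. It equals $\mu_{i'}^{-|V_{i'}|}\le(\log H)^{|V_{i'}|}$ if $(n_p)_{p\in V_{i'}}$ enumerates $S_{i'}$, and it vanishes otherwise. So it is bounded by $\nu^{V_{i'}}[n]$.

Take the remaining blocks to be empty. There are at most $2M_{i-1}d$ primes up to $M_{i-1}H$. Hence $F$ is a sum of at most $4^{M_{i-1}d}$ majorized products. By Proposition 9 and (8), these $j$ contribute at most
$$d\,\Big(4^{M_{i-1}}C_1(\delta_i^*)^{\sigma/(64k)}\Big)^d\le d\,e^{-(B_0+1)d}\le\Delta_{i-1}.$$

**Conclusion.** Also $|\mathbb E_{\mathcal A}F-\bar F|\le\Delta_{i-1}$. So the left side of (9) is at most $(2+2e^{2C_0d})\Delta_{i-1}\le\Delta_i$. ∎

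We now prove Theorem 2. Partition $S$ into $S_1,\dots,S_k$ with $|S_i|\le\sigma d$. Let $\mathcal P_i$ be the set of all primes $p\equiv a\pmod q$ in $(M_{i-1}H,M_iH]$.

By (8) and the prime number theorem for progressions, $\mu_i\sim2/(\delta_i^*\log H)$. So the data are admissible, and they remain so after deleting one position and one prime. Since $Y^{21}\le e^{\varepsilon H/2}$, Proposition 10 gives $(1+o(1))Z|\mathcal A|$ pairs $(n,\pi)$.

It remains to discard the pairs with $\pi(s)^2\mid n+s$ for some $s$. Fix $s\in S_i$ and $p\in\mathcal P_i$. Let $Z_{s,p}$ be the value of $Z$ after deleting $s$ and $p$, so that
$$\sum_{p\in\mathcal P_i}\frac{Z_{s,p}}p=Z.$$
The subprogression of $\mathcal A$ on which $p^2\mid n+s$ has between $Y^{21}$ and $2|\mathcal A|/p^2$ terms. By Proposition 10 for the reduced data, at most $4Z_{s,p}|\mathcal A|/p^2$ pairs have $\pi(s)=p$ and $p^2\mid n+s$.

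Sum over $p>2H$ and $s\in S$. We discard at most
$$\frac{2|S|}H\,Z|\mathcal A|=o(Z|\mathcal A|)$$
pairs. Any remaining pair gives the required $n$. This proves Theorem 2, and hence Theorem 1. ∎

## 8. Proof of Theorem 3

We use Radomskii's short-translate lemma.

**Lemma** ([R1, Lemma 5.1]). *Let $f\in\mathbb Z[t]$ be irreducible of positive degree with positive leading coefficient. There is $\eta_f>0$ such that the following holds for large $x$, with $Q=\prod_{p\le x}p$. Suppose $H\le x(\log x)^2$, $S\subseteq[H]$, $|S|\le\eta_fx$ and $b\in\mathbb Z$. Then there is an integer $1\le t\le e^x$ such that every $f(b+Qt+s)$ with $s\in S$ has a prime factor at most $\exp(x/(\log x)^5)$.*

In [R1] the class $b\bmod Q$ is chosen at random. We choose part of it by Richards's method instead.

Let $\rho(p)$ be the number of roots of $f$ modulo $p$. Enlarge the modulus $q$ of $\chi$ so that every $p\nmid q$ has $\rho(p)<p$, and has $\rho(p)=1$ if $\chi(p)\ne1$. Choose $a\in[q]$ coprime to $q$ with $\chi(a)\ne1$. For a small constant $c_f>0$, put
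$$x=\tfrac13\log X,\qquad H=\big\lfloor c_f\,x(\log x)^{1+1/\lambda}(\log_2x)^{-1/\lambda}\big\rfloor .$$

**Primes with $\chi(p)\notin\{0,1\}$.** For each such $p\le x$, let $t_p$ be the root of $f$ modulo $p$, and require
$$q(b-t_p)\equiv a\pmod p .$$
Then $p\mid qs+a$ implies $p\mid f(b+s)$.

Suppose $s\in[H]$ is not covered in this way. Since $\chi(qs+a)\notin\{0,1\}$, the number $qs+a$ has a prime factor $p$ with $\chi(p)\notin\{0,1\}$, and necessarily $p>x$. So $qs+a=mp$ with $m\le2qH/x\le(\log x)^2$. Every prime factor of $m$ is less than $x$, so it lies in the kernel of $\chi$.

By Chebyshev's bound and Mertens' theorem for progressions, the number of such $s$ is
$$\ll\frac H{\log x}\prod_{\substack{p\le(\log x)^2\\\chi(p)=1}}\Big(1-\frac1p\Big)^{-1}\ll\frac{H(\log_2x)^{1/\lambda}}{\log x}.$$

**Primes with $\chi(p)=1$.** These are still free. The prime ideal theorem gives $\prod_{p\le x,\,p\nmid q}(1-\rho(p)/p)\asymp1/\log x$; see [R1, Lemma 4.1]. The primes with $\chi(p)\ne1$ contribute a factor $\asymp(\log x)^{-1+1/\lambda}$ to this product. Hence
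$$\prod_{\substack{p\le x\\\chi(p)=1}}\Big(1-\frac{\rho(p)}p\Big)\asymp(\log x)^{-1/\lambda}.$$
Average over $b$ modulo these primes. Some choice leaves a set $S$ of uncovered positions with
$$|S|\ll_f\frac{H(\log_2x)^{1/\lambda}}{(\log x)^{1+1/\lambda}}\le c_fx .$$
So $|S|\le\eta_fx$ if $c_f$ is small enough.

**The translate.** Choose $b$ in the prescribed classes with $X/2<b\le X/2+Q$, and apply the lemma. Since $Qe^x=X^{2/3+o(1)}$, all the integers $n=b+Qt+s$ with $s\in[H]$ lie in $(X/2,X]$. Each $f(n)$ has a prime factor at most $X^{1/3}$, while $f(n)\gg X$. So every $f(n)$ is composite.

**The examples.** For a cubic of non-square discriminant $D$, take $\chi=\left(\frac{4D}{\cdot}\right)$. If $p$ is large and $\chi(p)=-1$, then Frobenius acts on the roots as a transposition, so $\rho(p)=1$.

For a binomial of odd prime degree $\ell$, take the Legendre symbol modulo $\ell$. If $\chi(p)=-1$, then $p\not\equiv1\pmod\ell$. So $t\mapsto t^\ell$ permutes $\mathbb F_p$, and $\rho(p)=1$ for large $p$. ∎

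## References

[DEKKM] R. Dietmann, C. Elsholtz, A. Kalmynin, S. Konyagin, J. Maynard, *Longer gaps between values of binary quadratic forms*, Int. Math. Res. Not. (2023).

[E] P. Erdős, *Some problems and results in elementary number theory*, Publ. Math. Debrecen 2 (1951).

[FG] K. Ford, M. Gabdullin, *Long strings of consecutive composite values of polynomials*, Trans. Amer. Math. Soc. (2025).

[FKMPT] K. Ford, S. Konyagin, J. Maynard, C. Pomerance, T. Tao, *Long gaps in sieved sets*, J. Eur. Math. Soc. 23 (2021); corrigendum, 25 (2023).

[GR] S. W. Graham, C. J. Ringrose, *Lower bounds for least quadratic non-residues*, in *Analytic Number Theory*, Birkhäuser, 1990.

[GT] B. Green, T. Tao, *Linear equations in primes*, Ann. of Math. 171 (2010).

[HB] D. R. Heath-Brown, *Hybrid bounds for Dirichlet L-functions*, Invent. Math. 47 (1978).

[N] H. H. Nguyen, *Local leakage resilience of Shamir secret sharing: below half threshold rate*, arXiv:2610.17711.

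[O] OpenAI, *Improved long gaps between primes*, preprint, 2026.

[R1] A. Radomskii, *Long intervals of consecutive composite values of polynomials*, arXiv:2610.10762.

[R2] A. Radomskii, *On sums of two squares and a basis of order 2*, arXiv:2604.20653.

[Ri] I. Richards, *On the gaps between numbers which are sums of two squares*, Adv. Math. 46 (1982).

[RR] O. Ramaré, I. Z. Ruzsa, *Additive properties of dense subsets of sifted sequences*, J. Théor. Nombres Bordeaux 13 (2001).

[SW] Y. Sun, M. Wootters, *Improved local leakage resilience of Shamir secret sharing and worst-case optimal polynomial intersection*, arXiv:2610.12357.
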